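\documentclass{amsart}

\usepackage[margin=1.10in]{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{qn}[thm]{Question}

\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\define}[1]{\textbf{#1}}
\renewcommand{\subset}{\subseteq}

\title{Ball carving, entropy growth, and the cop number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that the cop number of a connected graph on $n$ vertices is
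  $O(n^{2/3}\log^2 n)$. This establishes the weak Meyniel conjecture, which
  asks for a bound $O(n^{1-\ve})$ with $\ve>0$ fixed. For graphs of diameter
  $D$ we obtain $O(\sqrt{nD}\log^{5/2}n)$, which is Meyniel's bound up to
  logarithmic factors when $D$ is polylogarithmic. For strongly connected
  digraphs we obtain $O(n^{3/4}\log^2 n)$. The proofs combine ball carving, in
  the form of the F{\o}lner layerings of Greb\'ik, Marks, Rozho\v{n}, and
  Shinko, with an entropy argument showing that a single cop catches a random
  trajectory with probability $\Omega(n^{-1/2})$, whatever its distribution.
  We finish by explaining why the method stops short of Meyniel's conjecture
  itself.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the game of cops and robbers, introduced by Quilliot
\cite{Q} and by Nowakowski and Winkler \cite{NW}. Several cops and one robber
occupy vertices of a finite connected graph $G$. The two sides take turns
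moving along edges, in full view of each other, and the cops try to land on the
robber. The \define{cop number} $c(G)$, defined by Aigner and Fromme \cite{AF},
is the least number of cops that can always do so. The central open problem
about the game is Meyniel's conjecture from 1985, recorded in \cite{F}, that
$c(G)=O(\sqrt n)$ for connected graphs on $n$ vertices. Incidence graphs of
projective planes show that this would be optimal.

Progress on general upper bounds has been slow. Frankl \cite{F} proved
$c(G)=O(n\log\log n/\log n)$, and Chiniforooshan \cite{C} improved this to
$O(n/\log n)$. The best bound that we know of is
\[
  c(G)\leq n\,2^{-(1-o(1))\sqrt{\log_2 n}},
\]
found independently by Lu and Peng \cite{LP}, Scott and Sudakov \cite{SS}, and
Frieze, Krivelevich, and Loh \cite{FKL}. All of these bounds are $n^{1-o(1)}$.
The assertion that $c(G)=O(n^{1-\ve})$ for some absolute $\ve>0$ is known as the
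\define{weak} or \define{soft Meyniel conjecture}; see the survey \cite{BB}.

More is known for special classes. Meyniel's conjecture holds for random
graphs, by work of Pra{\l}at and Wormald \cite{PW} following Bollob\'as, Kun,
and Leader \cite{BKL}. The weak conjecture was proved for bounded degree
expanders by Bradshaw, Hosseini, Mohar, and Stacho \cite{BHMS}.

Our main result is that the weak conjecture is true. Throughout the paper
$n\geq3$, logarithms are natural, and implied constants are absolute.

\begin{thmA}
  Every connected graph $G$ on $n$ vertices has $c(G)=O(n^{2/3}\log^2 n)$.
\end{thmA}

For graphs of small diameter we reach Meyniel's exponent:

\begin{thmB}
  Every connected graph $G$ on $n$ vertices with diameter at most $D$ has
  \[c(G)=O(\sqrt{nD}\,\log^{5/2}n).\]
\end{thmB}

Thus $c(G)\leq n^{1/2+o(1)}$ whenever the diameter is $n^{o(1)}$, and in
particular for all expanders. For comparison, Lu and Peng \cite{LP} proved
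Meyniel's conjecture in diameter $2$, and Hosseini, Knox, and Mohar \cite{HKM}
obtained the exponents $4/7$ in diameter $3$ and $3/5$ in diameter $4$. In both
papers the exponent for diameter $D$ tends to $1$ as $D\to\infty$.

The game also makes sense on a strongly connected digraph, where both sides
must respect the direction of the arcs. Here the best general bound that we know
of is $O(n(\log\log n)^2/\log n)$, from \cite{FKL}. We again save a power of
$n$:

\begin{thmC}
  Every strongly connected digraph $G$ on $n$ vertices has
  $c(G)=O(n^{3/4}\log^2 n)$. If its diameter is at most $D$, then
  $c(G)=O(D\sqrt n\log^2 n)$.
\end{thmC}

The proofs rest on two tools. The first is ball carving, which we take from the
work of Greb\'ik, Marks, Rozho\v{n}, and Shinko \cite{GMRS} on Borel
hyperfiniteness. The method itself goes back to distributed computing
\cite{AGLP} and approximation algorithms \cite{LR}. Its key idea is that growth
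ratios telescope, so that a bound on total growth forces a scale at which there
is almost no growth. In \cite{GMRS} this is used to remove F{\o}lner sets from a
space repeatedly, each boundary being charged to the set it surrounds. We use it
in the same way in Section~\ref{sec:carving}, to confine the robber to a set of
small diameter. We then use it again with entropy in place of volume. There it
finds an interval of time in which the robber reveals almost nothing about his
distant future, and this is when the cops take up their positions.

The second tool is an estimate for one cop facing a robber whose whole
trajectory is drawn in advance from a known distribution. The cop sees only the
part of the trajectory that has been played so far. The terminology in the
following statement is fixed in Section~\ref{sec:prelim}.

\begin{thmD}
  Let $G$ be a digraph on $n$ vertices, let $U\subset V(G)$ have weak diameter
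  at most $D$, where $D\geq1$ is an integer, and let $o\in U$. Put
  $L=\lceil\log n\rceil$.
  \begin{enumerate}
    \item Suppose $G$ is a graph and $X$ is a random path of length
    $L(L+3)(D+1)$ in $U$. Then some plan from $o$ catches $X$ with probability
    at least $\frac1{110}\sqrt{L(D+1)/n}$.
    \item Suppose $X$ is a random trajectory of length $LD$ in $U$. Then some
    plan from $o$ catches $X$ with probability at least $(en)^{-1/2}$.
  \end{enumerate}
\end{thmD}

The square root arises as follows. A cop who guesses a future position of the
robber and waits there must pay for all of its entropy, which can be $\log n$.
In (1) the cop instead walks backwards along a guessed future, towards the
robber. The gap between them is closed in equal parts by the two players, and
only the robber's steps cost the cop anything. On average over starting times he
pays for half of the entropy. In a digraph the cop cannot walk backwards, so in
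(2) he imitates a second robber with the same destination, and the factor of one
half comes from the symmetry between the two robbers. That step uses the
conservation law for directed information of Massey and Massey \cite{MM}. We
have not seen either halving argument applied to this game before.

Theorem D places no restriction on the distribution. The greedy covering
argument therefore turns it into a team of cops that catches \emph{every}
trajectory, and so wins the usual game. This loses a factor of about $D$, which
is why we do not prove Meyniel's conjecture in full. We discuss the loss in
Section~\ref{sec:limits}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Graphs and digraphs}

We regard a graph as a digraph in which every arc has a reverse. Let $G$ be a
digraph on $n$ vertices. A \define{trajectory} of length $T$ is a sequence
$x=(x_0,\ldots,x_T)$ in which, for each $s<T$, either $x_{s+1}=x_s$ or
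$x_sx_{s+1}$ is an arc. It is a \define{path} if its entries are distinct, and
it is \define{in $U$} if its entries belong to $U$. We write
$x_{\leq s}=(x_0,\ldots,x_s)$ and $x_{<s}=x_{\leq s-1}$. A \define{random}
trajectory or path may have any distribution at all. Outcomes of probability
zero are always discarded.

Let $d(x,y)$ be the least length of a path from $x$ to $y$, and let
$B_r(x)=\{y:d(x,y)\leq r\}$. For a set $A$, put
$B_r(A)=\bigcup_{x\in A}B_r(x)$. The \define{weak diameter} of $U\subset V(G)$
is $\max_{x,y\in U}d(x,y)$, where distances are measured in $G$. By a
\define{component} we mean a strongly connected component. The subgraph induced
on $W$ is $G[W]$, and $G-S=G[V(G)\setminus S]$.

\subsection{The game}

The cops choose their starting vertices, and then the robber chooses his. The
sides then alternate, beginning with the cops. On a turn each member of the side
either stays put or follows an arc. Several cops may share a vertex. The cops
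win if one of them is ever on the same vertex as the robber.

\begin{defn}
  A \define{plan from $o$} is a rule assigning a vertex $y_s$ to each finite
  sequence of vertices $(x_0,\ldots,x_s)$, such that $y_{-1}=o,y_0,y_1,\ldots$
  is always a trajectory. The plan \define{catches} $(x_0,\ldots,x_T)$ if
  $x_s\in\{y_{s-1},y_s\}$ for some $0\leq s\leq T$.
\end{defn}

So a plan is a strategy for one cop, whose \define{move $s$} is made after
seeing $x_s$. When we describe a plan, the cop stays put in every situation the
description does not cover. We also let him use random choices that are
independent of the robber's trajectory. This is harmless: some fixed outcome of
those choices catches a given random trajectory with at least the average
probability.

The following is the usual greedy bound for set cover, as in \cite{Lo}.

\begin{lem}\label{lem:cover}
  Let $\calW$ be a set of trajectories of length $T$, and let $p>0$. Suppose
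  that every random element of $\calW$ is caught with probability at least $p$
  by some plan from $o$. Then there is a list of at most
  $1+p^{-1}(T+1)\log n$ plans from $o$ such that each element of $\calW$ is
  caught by a plan on the list.
\end{lem}
\begin{proof}
  Choose plans one at a time, applying the hypothesis to the uniform
  distribution on the trajectories not yet caught. After $k$ choices at most
  $n^{T+1}e^{-pk}$ trajectories remain, and this is less than $1$ once
  $k>p^{-1}(T+1)\log n$.
\end{proof}

Suppose a team of cops stands at $o$ and each member follows one plan from such
a list. We call this an \define{attack}. An attack captures the robber whenever
his current position and his next $T$ positions form an element of $\calW$. It
does not matter that he sees the cops and reacts to them.

\subsection{Entropy}

For random variables with finitely many values, $H(A\mid C)$ denotes conditional
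Shannon entropy and $I(A;B\mid C)$ denotes conditional mutual information. We
use the chain rule, nonnegativity, and the data processing inequality; see
\cite[Chapter 2]{CT}. We also put $\eta(t)=-t\log t$, with $\eta(0)=0$. This
function is concave and nonnegative on $[0,1]$, and $\eta(1)=0$.

\section{F{\o}lner layerings and ball carving}
\label{sec:carving}

In this section we find a small set of vertices whose removal leaves only
components of small weak diameter. The results are finite versions of known
ones, and we include their short proofs. Fix $0<\ve\leq1$ and put
\[
  r=\lceil2\ve^{-1}\log n\rceil\leq3\ve^{-1}\log n.
\]

\begin{prop}\label{prop:ball}
  For every vertex $x$ of a digraph with at most $n$ vertices, there is
  $0\leq j<r$ such that $|B_{j+1}(x)|\leq(1+\ve)|B_j(x)|$.
\end{prop}
\begin{proof}
  The product of the $r$ ratios $|B_{j+1}(x)|/|B_j(x)|$ is $|B_r(x)|$, and
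  $|B_r(x)|\leq n\leq e^{\ve r/2}\leq(1+\ve)^r$.
\end{proof}

The next definition is the one in \cite[Section 3]{GMRS}. Since our graphs are
finite, one set in each layer is enough.

\begin{defn}
  An \define{$\ve$-F{\o}lner layering} of a graph $G$ is a sequence of nonempty
  sets $A_0,\ldots,A_{k-1}$ with the following property. If $V_0=V(G)$ and
  $V_{i+1}=V_i\setminus B_1(A_i)$, then $V_k=\emptyset$, and for all $i<k$,
  \[
    A_i\subset V_i\quad\text{and}\quad|B_1(A_i)\cap V_i|\leq(1+\ve)|A_i|.
  \]
\end{defn}

\begin{lem}\label{lem:carve}
  Every graph $G$ on $n$ vertices has a set $S$ of at most $\ve n$ vertices such
  that each component of $G-S$ has weak diameter at most $2r$.
\end{lem}
\begin{proof}
  While $V_i$ is nonempty, apply Proposition~\ref{prop:ball} in $G[V_i]$ to any
  vertex $x$, and let $A_i$ be the resulting ball $B_j(x)$ of $G[V_i]$. This
  produces an $\ve$-F{\o}lner layering by sets of weak diameter at most $2r$.
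  Let $S$ be the complement of $\bigcup_iA_i$. It is the union of the sets
  $(B_1(A_i)\cap V_i)\setminus A_i$, so $|S|\leq\ve\sum_i|A_i|\leq\ve n$. If
  $i<i'$, then $A_{i'}$ is disjoint from $B_1(A_i)$. Hence each component of
  $G-S$ lies in a single $A_i$.
\end{proof}

In a digraph a ball need not have small weak diameter, so the pieces must be
carved again. The following recursion is standard; compare \cite{LR,Se}. Ball
growing was applied to the directed game in \cite{FKL}.

\begin{lem}\label{lem:dicarve}
  Every digraph $G$ on $n$ vertices has a set $S$ of at most $\ve n\log_2n$
  vertices such that each component of $G-S$ has weak diameter at most $2r$.
\end{lem}
\begin{proof}
  We show by induction on $|W|$ that every nonempty $W\subset V(G)$ has a subset
  $S_W$ of size at most $\ve|W|\log_2|W|$ such that each component of
  $G[W]-S_W$ has weak diameter at most $2r$ in $G$.

  If $W$ has weak diameter at most $2r$, take $S_W=\emptyset$. Otherwise choose
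  $x,y\in W$ with $d(x,y)>2r$. The $r$-ball around $x$ in $G[W]$ is disjoint
  from the $r$-ball around $y$ in the reverse of $G[W]$. So one of these balls
  has at most $|W|/2$ vertices. Reversing all arcs changes neither components
  nor weak diameters, so we may assume it is the first.

  Apply Proposition~\ref{prop:ball} to $x$ in $G[W]$, and let $A\subset A^+$ be
  the resulting balls of radii $j$ and $j+1$. Put $W'=W\setminus A^+$, which
  contains $y$, and let
  \[
    S_W=(A^+\setminus A)\cup S_A\cup S_{W'}.
  \]
  There is no arc from $A$ to $W'$. So each component of $G[W]-S_W$ is a
  component of $G[A]-S_A$ or of $G[W']-S_{W'}$. Since $|A|\leq|W|/2$,
  \[
    |S_W|\leq\ve|A|(1+\log_2|A|)+\ve|W'|\log_2|W'|\leq\ve|W|\log_2|W|.\qedhere
  \]
\end{proof}

\section{Entropy growth}
\label{sec:entropy}

In this section we prove part (1) of Theorem D. Fix a graph $G$ on $n$ vertices,
a set $U$ of weak diameter at most $D$, a vertex $o\in U$, and a random path
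$X=(X_0,\ldots,X_T)$ in $U$. All sums over vertices range over $U$, and
$\one_x$ is the indicator function of the vertex $x$.

\begin{defn}
  For $0\leq s\leq w\leq T$, the \define{forecast} $g_{s,w}$ is the random
  function
  \[
    g_{s,w}(y)=\sum_{u=s+1}^{w}\P(X_u=y\mid X_{\leq s}).
  \]
  The \define{entropy growth function} of $X$ is
  \[
    \Psi(s,w)=\E\sum_y\eta(g_{s,w}(y)).
  \]
  For $s<w$ we write $\iota(s,w)=\Psi(s,w)-\Psi(s+1,w)$.
\end{defn}

Because $X$ is a path, $g_{s,w}(y)$ is the conditional probability that $y$ is
one of $X_{s+1},\ldots,X_w$. Hence
\begin{equation}\label{eq:basic}
  0\leq g_{s,w}\leq1,\qquad g_{s,w}(X_s)=0,\qquad\sum_yg_{s,w}(y)=w-s.
\end{equation}
For $s<w$ we also have
\begin{equation}\label{eq:martingale}
  g_{s,w}=\E\bigl[\one_{X_{s+1}}+g_{s+1,w}\bigm|X_{\leq s}\bigr].
\end{equation}

The function $\Psi$ plays the role that the logarithm of the volume of a ball
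played in Section~\ref{sec:carving}. It grows with the gap $w-s$, and its total
growth is bounded:

\begin{prop}\label{prop:psi}
  We have $\Psi(w,w)=0$. If $s<w$, then $\iota(s,w)\geq0$ and
  \[
    0\leq\Psi(s,w)\leq(w-s)\log\frac{n}{w-s}.
  \]
\end{prop}
\begin{proof}
  The first statement holds because $g_{w,w}=0$. The bounds on $\Psi(s,w)$
  follow from \eqref{eq:basic} and the concavity of $\eta$. Since
  $g_{s+1,w}(X_{s+1})=0$ and $\eta(0)=\eta(1)=0$, adding $\one_{X_{s+1}}$ to
  $g_{s+1,w}$ does not change $\sum_y\eta(g_{s+1,w}(y))$. So
  \eqref{eq:martingale} and Jensen's inequality give
  $\Psi(s,w)\geq\Psi(s+1,w)$.
\end{proof}

We now analyze a cop who picks a vertex of the forecast and walks backwards from
it. For $D\leq a<v\leq T$, define the \define{cost}
\begin{equation}\label{eq:cost}
  C(a,v)=\Psi(a-D,v)-\Psi(a,v)+\sum_{0\leq j<(v-a)/2}\iota(a+j,v-j).
\end{equation}
The difference of the first two terms accounts for the time he needs to reach
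his starting point. The sum has one term for each of the robber's later steps.

\begin{lem}\label{lem:run}
  Let $D\leq a<v\leq T$ and $N=v-a$. Some plan from $o$ catches $X$ with
  probability at least
  \[
    \frac{N}{N+D}\exp\left(-\frac{C(a,v)}{N}\right).
  \]
\end{lem}
\begin{proof}
  The cop waits at $o$ until he sees $X_{a-D}$. He then picks $y\in U$ with
  probability $g_{a-D,v}(y)/(N+D)$, and uses moves $a-D,\ldots,a$ to reach $y$.
  After this the play passes through the \emph{stages}
  \[
    (a,v)\to(a+1,v)\to(a+1,v-1)\to(a+2,v-1)\to(a+2,v-2)\to\cdots,
  \]
  stopping when the two coordinates agree. There are $N$ transitions. A
  transition $(s,w)\to(s+1,w)$ is the robber's step to $X_{s+1}$. A transition
  $(s,w)\to(s,w-1)$ is move $s$ of the cop, which is made as follows. Put
  \[
    f(y,z)=\sum_{u=s+1}^{w}\P(X_{u-1}=y,\ X_u=z\mid X_{\leq s}).
  \]
  Then
  \begin{equation}\label{eq:flow}
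    \sum_yf(y,z)=g_{s,w}(z)\qquad\text{and}\qquad
    \sum_zf(y,z)=\one_{X_s}(y)+g_{s,w-1}(y).
  \end{equation}
  If the cop is at $z$ and $g_{s,w}(z)>0$, he moves to $y$ with probability
  $f(y,z)/g_{s,w}(z)$. This is legal because $G$ is undirected.

  Say that a \emph{meeting} occurs in a transition if the cop and the robber are
  on the same vertex immediately after it. Let $c_i$ be the conditional
  probability, given $X$, that the first meeting occurs in the $i$th transition.
  The probability $p$ of catching $X$ satisfies $p\geq\E\sum_{i=1}^Nc_i$.

  At a stage $(s,w)$, let $m(y)$ be the conditional probability, given $X$, that
  the cop is at $y$ and that no meeting has occurred in the transitions so far.
  This depends only on $X_{\leq s}$. We will check by induction that $m(y)>0$
  whenever $g_{s,w}(y)>0$, and that $c_i>0$. Define the potential of the stage
  by
  \[
    \Phi=\E\sum_yg_{s,w}(y)\log\frac{m(y)}{g_{s,w}(y)}
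        =\E\sum_yg_{s,w}(y)\log m(y)+\Psi(s,w),
  \]
  where terms with $g_{s,w}(y)=0$ are omitted. Let $\Phi_i$ be the potential
  after $i$ transitions. Then $\Phi_N=0$.

  \emph{The first stage.} Here $m=g_{a-D,v}/(N+D)$. We have
  $\E[g_{a,v}\mid X_{\leq a-D}]\leq g_{a-D,v}$, so $m$ is positive wherever
  $g_{a,v}$ is. Since $\log g_{a-D,v}\leq0$, the same inequality gives
  $\E\sum_yg_{a,v}(y)\log g_{a-D,v}(y)\geq-\Psi(a-D,v)$. Therefore
  \begin{equation}\label{eq:start}
    \Phi_0\geq-N\log(N+D)-\Psi(a-D,v)+\Psi(a,v).
  \end{equation}

  \emph{A step of the robber.} Suppose the $i$th transition is
  $(s,w)\to(s+1,w)$, and let $m$ be the function before it. Then
  $c_i=m(X_{s+1})$, and the new function agrees with $m$ except at $X_{s+1}$,
  where $g_{s+1,w}$ vanishes. By \eqref{eq:martingale}, the support of
  $\one_{X_{s+1}}+g_{s+1,w}$ lies in that of $g_{s,w}$. This gives the
  positivity statements. As $m$ depends only on $X_{\leq s}$, equation
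  \eqref{eq:martingale} also gives
  \[
    \E\sum_yg_{s,w}(y)\log m(y)=\E\log c_i+\E\sum_yg_{s+1,w}(y)\log m(y).
  \]
  Thus
  \begin{equation}\label{eq:robber}
    \E\log c_i+\Phi_i=\Phi_{i-1}-\iota(s,w).
  \end{equation}

  \emph{A move of the cop.} Suppose the $i$th transition is $(s,w)\to(s,w-1)$,
  and let $m$ be the function before it. Let $\tilde m(y)$ be the conditional
  probability that the cop is at $y$ after the move and that no meeting occurred
  before the move. Then $c_i=\tilde m(X_s)$, and the new function agrees with
  $\tilde m$ except at $X_s$. Write $h=\one_{X_s}+g_{s,w-1}$. If $h(y)>0$, then
  \[
    \frac{\tilde m(y)}{h(y)}\geq
    \sum_{z:\,f(y,z)>0}\frac{f(y,z)}{h(y)}\cdot\frac{m(z)}{g_{s,w}(z)}.
  \]
  By \eqref{eq:flow}, the right side is a weighted average of positive numbers,
  which gives the positivity statements. Take logarithms, use concavity, multiply
  by $h(y)$, and sum over $y$. Using \eqref{eq:flow} again, we get
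  \[
    \sum_yh(y)\log\frac{\tilde m(y)}{h(y)}\geq
    \sum_zg_{s,w}(z)\log\frac{m(z)}{g_{s,w}(z)}.
  \]
  Since $g_{s,w-1}(X_s)=0$, the term $y=X_s$ on the left is $\log c_i$. The
  other terms have total expectation $\Phi_i$. Thus
  \begin{equation}\label{eq:cop}
    \E\log c_i+\Phi_i\geq\Phi_{i-1}.
  \end{equation}

  The robber's steps start from the stages $(a+j,v-j)$ with $0\leq j<N/2$.
  Adding \eqref{eq:robber} and \eqref{eq:cop} over all transitions, and using
  \eqref{eq:start}, we obtain
  \[
    \sum_{i=1}^N\E\log c_i\geq-N\log(N+D)-C(a,v).
  \]
  By Jensen's inequality, $\log(p/N)\geq\frac1N\sum_i\E\log c_i$, and the lemma
  follows.
\end{proof}

It remains to choose $a$ and $v$. We first find a scale at which $\Psi$ grows
slowly, as in Proposition~\ref{prop:ball}. We then observe that each increment
$\iota(s,w)$ is paid for by at most one of the cops at two consecutive scales.
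This gives part (1) of Theorem D:

\begin{thm}\label{thm:paths}
  Let $L=\lceil\log n\rceil$ and $K=L(D+1)$, and suppose $T=(L+3)K$. Then some
  plan from $o$ catches $X$ with probability at least $\frac1{110}\sqrt{K/n}$.
\end{thm}
\begin{proof}
  Note that $L\geq2$, and that $T<n$ because $X$ is a path. Let
  $J=\{3K+1,\ldots,T\}$, so that $|J|=LK$. For $0\leq i<L$ put $N_i=K+i(D+1)$.
  Since $N_i+D=N_{i+1}-1$, Proposition~\ref{prop:psi} shows that for each
  $v\in J$,
  \[
    \sum_{i<L}\bigl(\Psi(v-N_i-D,v)-\Psi(v-N_i+1,v)\bigr)
    \leq\Psi(v-2K,v)\leq2KL.
  \]
  So one of the numbers $N_i$, which we call $N$, satisfies
  \begin{equation}\label{eq:scale}
    \frac1{|J|}\sum_{v\in J}\bigl(\Psi(v-N-D,v)-\Psi(v-N+1,v)\bigr)\leq2K\leq2N.
  \end{equation}
  Here $K\leq N<2K$.

  We average the cost $C(v-M,v)$ over the $2LK$ pairs $(v,M)$ with $v\in J$ and
  $M\in\{N-1,N\}$. These costs are defined, since $v-M>K\geq D$. By monotonicity
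  of $\Psi$, the difference $\Psi(v-M-D,v)-\Psi(v-M,v)$ in \eqref{eq:cost} is at
  most the summand in \eqref{eq:scale}. So its average is at most $2N$.

  The remaining terms of \eqref{eq:cost} have the form $\iota(w-t,w)$, where
  $w=v-j$ and $t=M-2j$. They satisfy $2K<w\leq T$ and $1\leq t\leq N$. The parity
  of $t$ determines $M$, and then $(w,t)$ determines $j$ and $v$. So each pair
  $(w,t)$ occurs at most once among all $2LK$ costs. The total of these terms is
  therefore at most
  \[
    \sum_{w=2K+1}^{T}\ \sum_{t=1}^{N}\iota(w-t,w)
    =\sum_{w=2K+1}^{T}\Psi(w-N,w)\leq(L+1)KN\log\frac nN.
  \]
  Divide by $2LK$ and use $0\leq\log(n/N)\leq L$. We conclude that for some pair
  $(v,M)$,
  \[
    C(v-M,v)\leq2N+\frac N2\log\frac nN+\frac N2
    =\frac N2\left(\log\frac nN+5\right).
  \]
  Now $M\geq N-1\geq2L-1\geq L+1$, so
  \[
    \frac{C(v-M,v)}{M}\leq\frac12\left(\log\frac nN+5\right)+\frac{L+5}{2(L+1)}
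    \leq\frac12\log\frac nN+4.
  \]
  Also $M\geq K-1\geq D$. Lemma~\ref{lem:run} now gives a plan that catches $X$
  with probability at least $\frac12e^{-4}\sqrt{N/n}\geq\frac1{110}\sqrt{K/n}$.
\end{proof}

\section{The cop number of a graph}
\label{sec:graphs}

Theorem~\ref{thm:paths} applies only to a robber who does not revisit vertices.
We can force him to behave in this way at little expense. It is a familiar device
to send one cop after the robber to keep him moving. We send a line of cops.

\begin{lem}\label{lem:line}
  In a connected graph, $T+1$ cops have a strategy with the following property.
  If the robber is never captured, then from some time onwards any $T+1$
  consecutive positions of the robber are distinct.
\end{lem}
\begin{proof}
  The cops start on one vertex. One of them is the leader, and for
  $1\leq i\leq T$ the $i$th follower repeats the leader's moves with a delay of
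  $i$ turns. The leader maintains a path $P$ from his own position to the
  robber's, which is initially a shortest path. On each turn he advances one step
  along $P$, and the first vertex of $P$ is deleted. Suppose the robber's next
  position is $x$. If $x$ is not on $P$, we append it. If $x$ is on $P$, which
  includes the case that he stays put, we delete the part of $P$ after $x$.

  Suppose the robber is never captured, and let $x_0,x_1,\ldots$ be his
  positions. Measured just after the cops move, the length of $P$ is a positive
  integer. It never increases from one round to the next, and it decreases
  whenever the robber's next position is on $P$. So it is eventually a constant
  $\ell$, and from then on the robber always steps off $P$. For all sufficiently
  large $s$, just after move $s$ we therefore have $P=(x_{s-\ell},\ldots,x_s)$,
  and the followers occupy $x_{s-\ell-1},\ldots,x_{s-\ell-T}$. Since $x_{s+1}$ is
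  neither on $P$ nor occupied by a cop, it differs from all of
  $x_{s-\ell-T},\ldots,x_s$.
\end{proof}

\begin{prop}\label{prop:graph}
  Let $G$ be a connected graph on $n$ vertices, let $S\subset V(G)$, and let
  $D\geq1$ be an integer. If each component of $G-S$ has weak diameter at most
  $D$, then
  \[
    c(G)\leq|S|+O(\sqrt{nD}\,\log^{5/2}n).
  \]
\end{prop}
\begin{proof}
  We may assume that $D\leq n$. Let $L$, $K$, and $T$ be as in
  Theorem~\ref{thm:paths}. We use three teams. The first has one cop on each
  vertex of $S$, and never moves. The second consists of $T+1$ cops following
  Lemma~\ref{lem:line}. The third has
  \[
    k=\left\lfloor1+110(T+1)\sqrt{n/K}\,\log n\right\rfloor
     =O(\sqrt{nD}\,\log^{5/2}n)
  \]
  members. Since $T=O(D\log^2n)=O(\sqrt{nD}\log^2n)$, the total number of cops is
  as claimed.

  Suppose the robber is never captured. Because of the first team, he stays in
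  one component $U$ of $G-S$. Fix $o\in U$. By Theorem~\ref{thm:paths} and
  Lemma~\ref{lem:cover}, there is a list of at most $k$ plans from $o$ that
  together catch every path of length $T$ in $U$. The third team gathers at $o$,
  makes the corresponding attack, returns to $o$, and repeats this forever.
  Because of the second team, during every sufficiently late attack the robber's
  $T+1$ positions form a path in $U$. Such an attack captures him, which is a
  contradiction.
\end{proof}

Taking $S=\emptyset$ gives Theorem B. Combining the proposition with ball carving
gives Theorem A:

\begin{thm}
  Every connected graph $G$ on $n$ vertices has $c(G)=O(n^{2/3}\log^2n)$.
\end{thm}
\begin{proof}
  Put $\ve=n^{-1/3}\log^2n$. If $\ve>1$, then $c(G)\leq n<n^{2/3}\log^2n$.
  Otherwise, Lemma~\ref{lem:carve} provides a set $S$ with
  $|S|\leq n^{2/3}\log^2n$ such that the components of $G-S$ have weak diameter at
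  most $D=2r\leq6n^{1/3}/\log n$. For this $D$ we have
  $\sqrt{nD}\log^{5/2}n=O(n^{2/3}\log^2n)$, so Proposition~\ref{prop:graph}
  finishes the proof.
\end{proof}

\begin{remark}
  In an undirected graph one can also reduce the diameter by assigning cops to
  guard long shortest paths, using a lemma of Aigner and Fromme \cite{AF}. This is
  the route taken in \cite{LP,SS}. Ball carving has the advantage of working in
  digraphs as well, where that lemma is not available.
\end{remark}

\section{The cop number of a digraph}
\label{sec:digraphs}

We turn to part (2) of Theorem D. The cop will follow an imaginary second robber
who is heading for the same endpoint as the real one.

\begin{thm}\label{thm:walks}
  Let $G$ be a digraph on $n$ vertices, let $U$ have weak diameter at most $D$,
  and let $o\in U$. Let $L=\lceil\log n\rceil$, and let $X$ be a random trajectory
  of length $T=LD$ in $U$. Then some plan from $o$ catches $X$ with probability at
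  least $(en)^{-1/2}$.
\end{thm}
\begin{proof}
  Put $Z=X_T$. We again begin by finding a scale of slow growth. By the chain
  rule,
  \[
    \sum_{i<L}I(Z;X_{\leq(i+1)D}\mid X_{\leq iD})\leq H(Z)\leq\log n\leq L.
  \]
  So there are times $a$ and $b=a+D\leq T$ with
  $I(Z;X_{\leq b}\mid X_{\leq a})\leq1$.

  Let $Y$ be a random trajectory such that, conditionally on $(X_{\leq a},Z)$, the
  trajectories $X$ and $Y$ are independent and have the same distribution. Then
  $Y_{\leq a}=X_{\leq a}$ and $Y_T=X_T$, and $(X,Y)$ has the same distribution as
  $(Y,X)$. Write $P$ for this joint distribution. We use the customary shorthand
  in which, for example, $P(y_t\mid y_{<t},x_{\leq t})$ means
  $\P(Y_t=y_t\mid Y_{<t}=y_{<t},\ X_{\leq t}=x_{\leq t})$.

  The cop cannot follow $Y$, since it depends on the future of $X$. Instead he
  builds a trajectory $y$ as he goes. He waits at $o$ until he has seen
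  $x_{\leq a}$. He then samples $y_{\leq b}$ from $P(y_{\leq b}\mid x_{\leq a})$,
  and uses moves $a,\ldots,b$ to reach $y_b\in U$. For $b<t\leq T$, having seen
  $x_{\leq t}$, he samples $y_t$ from $P(y_t\mid y_{<t},x_{\leq t})$ and moves
  there. This is legal because $Y$ is a trajectory. If the conditioning event has
  probability zero, he gives up.

  Let $(x,y)$ be in the support of $P$. The probability that the robber plays $x$
  and the cop builds $y$ is
  \[
    Q(x,y)=P(x)\,P(y_{\leq b}\mid x_{\leq a})
    \prod_{t=b+1}^{T}P(y_t\mid y_{<t},x_{\leq t}).
  \]
  In that event the cop catches the robber, because $y_T=x_T$. By Jensen's
  inequality, the probability of catching $X$ is at least
  \begin{equation}\label{eq:kl}
    \E\,\frac{Q(X,Y)}{P(X,Y)}\geq e^{-\Lambda},
    \qquad\text{where}\quad\Lambda=\E\log\frac{P(X,Y)}{Q(X,Y)}.
  \end{equation}
  Expanding $P(x,y)$ in the order
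  $(x_{\leq b},y_{\leq b}),x_{b+1},y_{b+1},\ldots,x_T,y_T$ gives
  \[
    \frac{P(x,y)}{Q(x,y)}
    =\frac{P(y_{\leq b}\mid x_{\leq b})}{P(y_{\leq b}\mid x_{\leq a})}
    \prod_{t=b+1}^{T}\frac{P(x_t\mid x_{<t},y_{<t})}{P(x_t\mid x_{<t})}.
  \]
  Put $J_t=I(X_{\leq t};Y_{\leq t}\mid X_{\leq a})$. Then the last equation shows
  that
  \[
    \Lambda=J_b+\sum_{t=b+1}^{T}I(X_t;Y_{<t}\mid X_{<t}).
  \]

  For $t>a$, each of $X_{<t}$ and $Y_{<t}$ determines $X_{\leq a}$. So the chain
  rule gives
  \[
    J_t-J_{t-1}=I(X_t;Y_{<t}\mid X_{<t})+I(Y_t;X_{\leq t}\mid Y_{<t}).
  \]
  This is the conservation law of \cite{MM}. The second term is at least
  $I(Y_t;X_{<t}\mid Y_{<t})$, which equals the first term by the symmetry between
  $X$ and $Y$. Hence
  \[
    \Lambda\leq J_b+\tfrac12(J_T-J_b)=\tfrac12(J_b+J_T).
  \]
  Finally, $X$ and $Y$ are conditionally independent given $(X_{\leq a},Z)$. By
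  data processing, $J_t\leq I(X_{\leq t};Z\mid X_{\leq a})$. Thus $J_b\leq1$ and
  $J_T\leq\log n$, and the theorem follows from \eqref{eq:kl}.
\end{proof}

\begin{prop}\label{prop:digraph}
  Let $G$ be a strongly connected digraph on $n$ vertices, let $S\subset V(G)$,
  and let $D\geq1$ be an integer. If each component of $G-S$ has weak diameter at
  most $D$, then
  \[
    c(G)\leq|S|+O(D\sqrt n\log^2n).
  \]
\end{prop}
\begin{proof}
  Choose a vertex $o_U$ in each component $U$ of $G-S$. By
  Theorem~\ref{thm:walks} and Lemma~\ref{lem:cover}, there is a list of at most
  $k=O(D\sqrt n\log^2n)$ plans from $o_U$ that together catch every trajectory of
  length $LD$ in $U$. The bound $k$ is the same for all $U$.

  Keep one cop on each vertex of $S$. A further team of $k$ cops repeats the
  following steps forever. They note the component $U$ currently containing the
  robber, walk to $o_U$, and make the attack for $U$. They can reach $o_U$ because
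  $G$ is strongly connected.

  A robber who is never captured stays in $G-S$, and so cannot return to a
  component after leaving it. He therefore remains in one component from some time
  onwards. The first repetition that begins after this time captures him.
\end{proof}

We can now prove Theorem C:

\begin{thm}
  Every strongly connected digraph $G$ on $n$ vertices has
  $c(G)=O(n^{3/4}\log^2n)$. If its diameter is at most $D$, then
  $c(G)=O(D\sqrt n\log^2n)$.
\end{thm}
\begin{proof}
  The second statement is Proposition~\ref{prop:digraph} with $S=\emptyset$. For
  the first, put $\ve=n^{-1/4}\log n$. If $\ve>1$, then
  $c(G)\leq n<n^{3/4}\log^2n$. Otherwise, Lemma~\ref{lem:dicarve} provides a set
  $S$ of size $O(n^{3/4}\log^2n)$ such that the components of $G-S$ have weak
  diameter at most $2r\leq6n^{1/4}$. Now apply Proposition~\ref{prop:digraph}.
\end{proof}

\section{Towards Meyniel's conjecture}
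\label{sec:limits}

We close by locating the gap between Theorem A and Meyniel's conjecture. Let
$G_q$ be the incidence graph of a projective plane of order $q$. It has
$n=2(q^2+q+1)$ vertices, diameter $3$, and girth $6$, and it is $(q+1)$-regular.
A graph of girth at least $5$ has cop number at least its minimum degree
\cite{AF}, so $c(G_q)\geq q+1$. Hence the bounds for bounded diameter in
Theorems B and C are sharp up to logarithmic factors. By Lemma~\ref{lem:cover},
the exponent $1/2$ in Theorem~\ref{thm:walks} is sharp as well.

The loss for larger diameter comes from the factor $T$ in Lemma~\ref{lem:cover}.
That factor cannot be removed from the lemma in general.

\begin{remark}
  Consider a random trajectory in $G_q$ made of $\lceil\sqrt{en}\rceil$
  consecutive blocks, each with $3L+1$ positions. Its length is
  $T=O(\sqrt n\log n)$. Apply Theorem~\ref{thm:walks} to each block in turn,
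  conditioning on the earlier blocks and starting from the cop's current vertex.
  This gives one plan that catches the trajectory with probability at least
  $1-1/e$. On the other hand, catching every trajectory of length $T$ requires at
  least $c(G_q)=\Omega(T/\log n)$ plans. So Lemma~\ref{lem:cover} is optimal up to
  a factor $O(\log^2n)$.
\end{remark}

In this example $T$ is far larger than the diameter, and we do not know whether a
similar loss occurs in the range where we use the lemma.

\begin{qn}
  Is there a constant $C$ with the following property? Whenever $G$ is a graph on
  $n$ vertices, $U\subset V(G)$ has weak diameter at most $D$, and $o\in U$, there
  is $T=O(D\log^Cn)$ such that $O(\sqrt n\log^Cn)$ plans from $o$ together catch
  every path of length $T$ in $U$.
\end{qn}

A positive answer would give $c(G)=O(\sqrt n\log^{C+1}n)$ for all connected
graphs, by the proof of Proposition~\ref{prop:graph} and Lemma~\ref{lem:carve}
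with $\ve=n^{-1/2}$.

\begin{thebibliography}{BHMS23}

\bibitem[AF84]{AF}
M.~Aigner and M.~Fromme, \emph{A game of cops and robbers}, Discrete Appl. Math.
\textbf{8} (1984), 1--11.

\bibitem[AGLP89]{AGLP}
B.~Awerbuch, A.~V. Goldberg, M.~Luby, and S.~A. Plotkin, \emph{Network
decomposition and locality in distributed computation}, Proc. 30th IEEE Symposium
on Foundations of Computer Science (1989), 364--369.

\bibitem[BB12]{BB}
W.~Baird and A.~Bonato, \emph{Meyniel's conjecture on the cop number: a survey},
J. Comb. \textbf{3} (2012), 225--238.

\bibitem[BKL13]{BKL}
B.~Bollob\'as, G.~Kun, and I.~Leader, \emph{Cops and robbers in a random graph},
J. Combin. Theory Ser. B \textbf{103} (2013), 226--236.

\bibitem[BHMS23]{BHMS}
P.~Bradshaw, S.~A. Hosseini, B.~Mohar, and L.~Stacho, \emph{On the cop number of
graphs of high girth}, J. Graph Theory \textbf{102} (2023), 15--34.

\bibitem[Chi08]{C}
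E.~Chiniforooshan, \emph{A better bound for the cop number of general graphs},
J. Graph Theory \textbf{58} (2008), 45--48.

\bibitem[CT06]{CT}
T.~M. Cover and J.~A. Thomas, \emph{Elements of information theory}, 2nd ed.,
Wiley, 2006.

\bibitem[Fra87]{F}
P.~Frankl, \emph{Cops and robbers in graphs with large girth and Cayley graphs},
Discrete Appl. Math. \textbf{17} (1987), 301--305.

\bibitem[FKL12]{FKL}
A.~Frieze, M.~Krivelevich, and P.-S. Loh, \emph{Variations on cops and robbers},
J. Graph Theory \textbf{69} (2012), 383--402.

\bibitem[GMRS26]{GMRS}
J.~Greb\'ik, A.~S. Marks, V.~Rozho\v{n}, and F.~Shinko, \emph{Borel dimension
growth and hyperfiniteness}, arXiv:2608.22565 (2026).

\bibitem[HKM20]{HKM}
S.~A. Hosseini, F.~Knox, and B.~Mohar, \emph{Cops and robbers on graphs of bounded
diameter}, SIAM J. Discrete Math. \textbf{34} (2020), 1375--1384.

\bibitem[LR99]{LR}
T.~Leighton and S.~Rao, \emph{Multicommodity max-flow min-cut theorems and their
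use in designing approximation algorithms}, J. ACM \textbf{46} (1999), 787--832.

\bibitem[Lov75]{Lo}
L.~Lov\'asz, \emph{On the ratio of optimal integral and fractional covers},
Discrete Math. \textbf{13} (1975), 383--390.

\bibitem[LP12]{LP}
L.~Lu and X.~Peng, \emph{On Meyniel's conjecture of the cop number}, J. Graph
Theory \textbf{71} (2012), 192--205.

\bibitem[MM05]{MM}
J.~L. Massey and P.~C. Massey, \emph{Conservation of mutual and directed
information}, Proc. IEEE International Symposium on Information Theory (2005),
157--158.

\bibitem[NW83]{NW}
R.~Nowakowski and P.~Winkler, \emph{Vertex-to-vertex pursuit in a graph}, Discrete
Math. \textbf{43} (1983), 235--239.

\bibitem[PW16]{PW}
P.~Pra{\l}at and N.~Wormald, \emph{Meyniel's conjecture holds for random graphs},
Random Structures Algorithms \textbf{48} (2016), 396--421.

\bibitem[Qui78]{Q}
A.~Quilliot, \emph{Jeux et pointes fixes sur les graphes}, Th\`ese de 3\`eme
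cycle, Universit\'e de Paris VI, 1978.

\bibitem[SS11]{SS}
A.~Scott and B.~Sudakov, \emph{A bound for the cops and robbers problem}, SIAM J.
Discrete Math. \textbf{25} (2011), 1438--1442.

\bibitem[Sey95]{Se}
P.~D. Seymour, \emph{Packing directed circuits fractionally}, Combinatorica
\textbf{15} (1995), 281--288.

\end{thebibliography}

\end{document}
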